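\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cS{\mathcal{S}}
\def\pf{\medskip\centerline{\bf Proof:}\medskip\noindent}
\def\epf{\hfill$\square$\medskip}

\begin{document}

\title{Classification of Abel equations\\ integrable by quadratures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all Abel equations with algebraic coefficients that have a Liouvillian first integral. They form eight series, each described by explicit conditions on an integrating factor. One series is governed by Schwarz's list. Another comes from abelian varieties with complex multiplication and involves exactly 80 systems of exponents, up to conjugation and integer shifts. Each of these systems gives infinitely many inequivalent equations.
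\end{abstract}

\section{Introduction}

An Abel equation of the first kind is an equation
\begin{equation}\label{abel}
u'=P(x,u)=f_3(x)u^3+f_2(x)u^2+f_1(x)u+f_0(x),\qquad f_3\not\equiv0.
\end{equation}
Equations of the second kind take this form after a fractional linear substitution. Two equations (\ref{abel}) are \emph{equivalent} if they are related by a local analytic change of variables $x\to\phi(x)$, $u\to\psi_1(x)u+\psi_0(x)$.

The question of which Abel equations can be integrated goes back to Abel, Appell and R.~Liouville \cite{Abel,Appell,Liouville}, and it has been answered mainly by examples. Cheb-Terrab and Roche sorted the known cases into eleven classes and embedded them in a multi-parameter family \cite{CR1,CR2}. Opanasenko and Ferapontov \cite{OF} parametrised the solutions of a two-parameter family by hypergeometric functions, and drew attention to the lack of a general theory.

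Here we answer the question for integration by quadratures. We assume that the $f_i$ lie in the field $K$ of algebraic functions of $x$, with no restriction on their degrees. The equation is \emph{integrable by quadratures} if it has a non-constant first integral in a Liouvillian extension of $K(u)$. By Singer's theorem \cite{Singer,CP}, this holds if and only if it has a \emph{Darboux integrating factor}: a function $M$ such that
\[
\Omega=M(du-P\,dx)
\]
is closed and $dM/M$ has coefficients in $K(u)$. We shall see that, up to equivalence, the equation can be recovered from the form $M\,du$ at a single value of $x$. The classification is stated in terms of this form.

A \emph{Darboux form} is a multivalued form on the Riemann sphere, taken up to a constant factor,
\begin{equation}\label{form}
\omega=e^{R(u)}\prod_i(u-a_i)^{\alpha_i}\,du,\qquad \alpha_i\in\C,\quad \sum\alpha_i=-3 .
\end{equation}
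Here the $a_i\in\C$ are distinct. The function $R$ is rational, vanishes at infinity, and has poles only at the $a_i$, of orders $r_i\ge0$. We assume $(\alpha_i,r_i)\ne(0,0)$. Put $\kappa=\sum\alpha_ia_i-\lim_{u\to\infty}uR(u)$, and let $\omega$ evolve by the system
\begin{equation}\label{flow}
a_i'=P(a_i),\qquad R_x=-[PR_u]_-,\qquad P=u^3+\kappa u^2,
\end{equation}
where $[\ ]_-$ is the sum of the principal parts at the finite poles. We say that $\omega$ \emph{generates} the resulting Abel equation $u'=u^3+\kappa(x)u^2$.

We use the following terms.
\begin{itemize}
\item A point $a_i$ with $r_i=0$ and $\alpha_i\in\Z$ is a \emph{zero} or a \emph{pole}, according to the sign of $\alpha_i$. The simple zero at infinity is not counted. Residues are taken at the poles only.
\item The other points $a_i$ are \emph{singular}, and $n$ is the sum of $r_i+1$ over the singular points.
\item The form $\omega=M\,du$ is \emph{exact} if $\omega=d(\rho M)$ with $\rho$ rational.
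\item The form is \emph{algebraic} if $R=0$ and all $\alpha_i\in\Q$. Then $N$ is the least common denominator of the $\alpha_i$, and $\zeta=e^{2\pi i/N}$. The form is single-valued on a cyclic cover $Y$ of the sphere of degree $N$, and its \emph{periods} are taken over closed curves on $Y$.
\item For a unit $j$ modulo $N$, let $s_j=\sum_i\{j\alpha_i\}$ be the sum of fractional parts, so that $s_j+s_{-j}=n$. The unit is \emph{definite} if $s_j=1$ or $s_{-j}=1$.
\end{itemize}

\noindent{\bf Theorem 1.} {\it Every Abel equation with algebraic coefficients that is integrable by quadratures is equivalent to the equation generated by a Darboux form from the list below. Conversely, every form in the list generates an equation equivalent to one which has algebraic coefficients and is integrable by quadratures.
\begin{itemize}
\item[\rm I.] $\omega=dh$ with $h$ rational.
\item[\rm II.] $n=0$, and $\omega$ has at most one zero.
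\end{itemize}
In the remaining series $\omega$ has no zeros and is not exact.
\begin{itemize}
\item[\rm III.] $n=2$, and either $\omega$ is algebraic or only one residue is non-zero.
\item[\rm IV.] $n=3$, and all residues vanish.
\item[\rm V.] $n=4$ and $\omega=\chi(f)\,df+d(\chi(f)g)$. Here $f,g$ are rational, $f$ has degree two and a double zero, and $\chi(y)$ is $y^{-1/2}e^y$ or $y^{-1/2}(1-y)^\lambda$ with $\lambda\notin\Q$.
\item[\rm VI.] $\omega$ is algebraic, $n\ge4$, all units are definite, and all residues vanish.
\item[\rm VII.] $\omega$ is algebraic, $n\ge3$, $N\in\{3,4,6\}$, $s_{-1}=1$, all $\alpha_i\ge-1$, and the ratios of the residues lie in $\Q(\zeta)$.
\item[\rm VIII.] $\omega$ is algebraic, $\varphi(N)\ge4$, the indefinite units are exactly $\pm1$, all $\alpha_i>-1$, and the ratios of the periods lie in $\Q(\zeta)$.
\end{itemize}}

Here $\varphi$ is Euler's function. Series I accounts for the equations with an algebraic first integral. In the last three series the possible exponents can be listed. Multiply the non-integer $\alpha_i$ by a unit with $s_j=1$, and write their fractional parts as $k_i/N$. Then $(k_i)$ is a partition of $N$ into $n$ parts with no common divisor.

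For VII there are nine such partitions. For VI the condition is the classical criterion for finite hypergeometric monodromy. It gives Schwarz's list for $n=4$, while for $n\ge5$ it holds only for
\begin{equation}\label{sasaki}
N=6,\qquad (k_i)=(1,1,1,1,2)\ \text{ or }\ (1,1,1,1,1,1),
\end{equation}
by results of Sasaki and Cohen--Wolfart; see \cite{CW,GV}. For VIII we prove the following.

\medskip
\noindent{\bf Theorem 2.} {\it Up to order, integer shifts and multiplication by units, exactly $80$ systems of exponents occur in series {\rm VIII}. They are given by the $67$ partitions of $N=5,8,10,12$ into at least five parts with no common divisor, and by the following $13$ partitions:}
\[
\begin{array}{c|l}
N&(k_i)\\ \hline
9&(1,1,1,1,5)\\
14&(2,3,3,3,3),\ (1,3,3,3,4),\ (1,1,3,3,6),\ (1,1,3,3,3,3)\\
15&(1,1,1,4,8)\\
18&(1,3,3,3,8),\ (1,2,5,5,5),\ (2,2,4,5,5),\ (2,2,2,5,7),\ (2,2,2,2,5,5)\\
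30&(5,5,5,7,8),\ (3,3,3,7,14)
\end{array}
\]

The next result shows that the list in Theorem 1 cannot be shortened.

\medskip
\noindent{\bf Theorem 3.} {\it Consider Abel equations with algebraic coefficients and no algebraic first integral.
\begin{itemize}
\item[\rm(a)] If such an equation has a Darboux integrating factor whose form lies in one of the series {\rm III--VIII}, then it has no other, up to a constant.
\item[\rm(b)] Each of the series {\rm II--VIII} gives such equations.
\item[\rm(c)] Each of the $80$ systems of exponents gives infinitely many inequivalent such equations.
\end{itemize}}

In particular, an integrable equation always has an integrating factor with $n\le12$, and the bound $12$ is attained.

The paper is organised as follows. Section~\ref{sec:method} relates Abel equations to deformations of Darboux forms. Sections~\ref{sec:trans} and~\ref{sec:alg} show that the list in Theorem~1 is complete, and Section~\ref{sec:conv} proves the converse. Section~\ref{sec:known} compares the list with earlier work. Section~\ref{sec:ex} contains examples and the proof of Theorem~3, and Section~\ref{sec:list} the proof of Theorem~2. We close with some comments in Section~\ref{sec:concl}.

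\section{The method}\label{sec:method}

Let $D=\partial_x+P\partial_u$. We first describe the integrating factors.

\medskip
\noindent{\bf Lemma 1.} {\it A Darboux integrating factor of (\ref{abel}) can be written as $M=m(x)e^R\prod(u-a_i)^{\alpha_i}$, with $m'/m,\,a_i\in K$, $R\in K(u)$ and constant $\alpha_i$. For generic $x$ the form $M\,du$ is a Darboux form, and
\begin{equation}\label{adm}
a_i'=P(a_i),\qquad R_x=-[PR_u]_-,\qquad f_2=\kappa f_3.
\end{equation}
Conversely, a family of Darboux forms satisfying (\ref{adm}) gives an integrating factor, with $m$ found by a quadrature.}

\pf Expand $M_u/M$ in partial fractions. Its residues $\alpha_i$ are constant because $dM/M$ is closed, and this gives the stated expression for $M$. The condition $d\Omega=0$ reads $DM/M=-P_u$, that is,
\begin{equation}\label{div}
\frac{m'}m+R_x+PR_u+\sum_i\alpha_i\frac{P-a_i'}{u-a_i}+P_u=0.
\end{equation}
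A pole of $R$ at infinity would produce a term of degree at least three in $u$, which nothing could cancel. So we may absorb $R(\infty)$ in $m$.

The leading polar coefficient of (\ref{div}) at $a_i$ is a non-zero multiple of $P(a_i)-a_i'$. The remaining polar terms give the equation for $R_x$. The coefficient of $u^2$ is $(\sum\alpha_i+3)f_3$, and once it vanishes the coefficient of $u$ is $\kappa f_3-f_2$. The constant term determines $m'/m$. \epf

Thus the zeros, poles and singular points of $M\,du$ are solutions of (\ref{abel}). Near a generic point $x_0$, an equivalence with $\psi_1(x_0)=1$ and $\psi_0(x_0)=0$ makes $f_3=1$ and $f_1=f_0=0$. Then (\ref{adm}) becomes (\ref{flow}). Hence \emph{the equation is equivalent to the one generated by $M(x_0,u)\,du$}.

The Darboux forms with given $\alpha_i,r_i$ make up a smooth algebraic variety $\cS$. Call a tangent vector to $\cS$ \emph{admissible} if it satisfies (\ref{adm}) for some polynomial $P$ of degree at most three. At each point the admissible vectors form a space of dimension at most three.

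\medskip
\noindent{\bf Lemma 2.} {\it Let $M(t,u)\,du$ be an analytic arc in $\cS$, with any normalisation. Suppose that at $t=0$ we have $M_t+bM=G_u$, where $b\in\C$, the ratio $G/M$ is rational, and $G$ vanishes at the zeros of the form. Then the velocity of the arc at $t=0$ is admissible.}

\pf Put $P=-G/M$, so that $M_t/M+b=-P_u-PM_u/M$. The left side has poles only at the $a_i$, of order at most $r_i+1$, and it is bounded at infinity.

Suppose $P$ has a pole of order $l\ge1$ at a finite point with data $(\alpha,r)$, possibly $(0,0)$. Then the right side has a pole of order $l+r+1$, unless $r=0$ and $\alpha=l$. In that case the point is a zero at which $G\ne0$. So $P$ is a polynomial. If its degree is $l>3$, the right side grows like $u^{l-1}$. Therefore $\deg P\le3$, and (\ref{div}) holds. \epf

Let $H(\omega)$ be the space of forms $\rho\omega$, with $\rho$ rational and no residues at non-singular points, modulo exact forms. We use two standard facts about this twisted de Rham cohomology \cite{De}. First,
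\begin{equation}\label{dim}
\dim H(\omega)=\max(n-2,0).
\end{equation}
Second, the spaces $H(\omega)$ form a vector bundle over $\cS$, on which differentiation with respect to parameters is a connection.

If (\ref{abel}) has an algebraic first integral, the coefficients of its minimal polynomial give a first integral $h\in K(u)$. Then $h_u$ is an integrating factor, and we are in series I. \emph{In Sections~\ref{sec:trans} and~\ref{sec:alg} we assume that the equation is integrable by quadratures and has no algebraic first integral.} We shall find an integrating factor whose form $\omega$, for generic $x$, lies in one of the series II--VIII.

\section{Transcendental integrating factors}\label{sec:trans}

Suppose that no integrating factor is algebraic over $K(u)$. We use the structure theorem for transversely affine foliations. It was proved by Cousin and Pereira \cite{CP} when the first Betti number vanishes. The general case rests on \cite{LPT} and is stated in \cite{CLP}.

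\medskip
\noindent{\it A foliation with a Liouvillian first integral on a projective surface either is defined by a closed rational $1$-form on a generically finite cover, or is the pull-back under a rational map of a Riccati foliation with a Liouvillian first integral.}
\medskip

Only the second alternative is possible here. The map is dominant, since there is no algebraic first integral. The Riccati equation has an algebraic solution, possibly $\infty$, because otherwise its analogue of (\ref{div}) would reduce to $m'/m+P_u=0$ with $P$ quadratic. It has only one, because two algebraic solutions give an algebraic integrating factor. This solution is therefore rational, and we move it to infinity. We obtain a linear equation
\begin{equation}\label{lin}
dg+g\beta=\eta
\end{equation}
\emph{with no algebraic solution}, where $\beta,\eta$ are rational $1$-forms on a curve $C$.

Write the rational map as $(f,g)$, with $f$ taking values in $C$, and put $\chi=\exp\int\beta$. Then
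\[
\Omega=d(\chi(f)g)-f^*(\chi\eta),\qquad M=\chi(f)\rho,\quad \rho\in K(u).
\]
The function $\chi$ is transcendental, since $M$ is.

We claim that
\begin{equation}\label{zero}
\text{if $z\in K$ is a zero of $\omega$, then $f(x,z(x))$ is constant.}
\end{equation}
Otherwise $\chi(f)$ and $f^*\eta$ are regular along $u=z$, and $\chi(f)$ does not vanish there. As $\omega$ is regular there too, so is $g$. Since $z$ solves (\ref{abel}), the restriction of $(f,g)$ to $u=z$ is an algebraic solution of (\ref{lin}), a contradiction.

If $f$ does not depend on $u$, then $n=0$, and there are no zeros by (\ref{zero}). This is series II.

Now let $f$ have degree $q\ge1$ in $u$, so that $C=\PP^1$. The form $\omega$ is not exact. Indeed, if it were, taking the trace under $f$ would show that $\chi\eta$ is exact, and (\ref{lin}) would have a rational solution. Multiplying $g$ by a rational function on $C$, we arrange that $\beta$ has no simple pole with integer residue. We distinguish three kinds of \emph{special} points of $C$:
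\begin{itemize}
\item \emph{wild} points are multiple poles of $\beta$ and simple poles with residue outside $\Q$;
\item \emph{tame} points are the other poles of $\beta$;
\item \emph{logarithmic} points are regular points of $\beta$ where $\chi\eta$ has a non-zero residue.
\end{itemize}
Since $\chi$ is transcendental, the orders of the wild poles add up to at least two.

Regard $Df$ as a rational section of $f^*TC$ on the projective $u$-line over $K$. It is non-zero, it is regular at finite points, and it has at most a simple pole at infinity. Let $\nu(p)$ be its order at $p$, increased by one if $p=\infty$. Then
\begin{equation}\label{count}
\nu(p)\ge0,\qquad \sum_p\nu(p)=2q+1.
\end{equation}
Suppose $f(p)=c$ is a constant point of $C$, with ramification index $e$. Differentiation gives $\nu(p)\ge e$ if $p$ is a solution of (\ref{abel}), and $\nu(p)=e-1$ otherwise. The point $\infty$ is not a solution. If $p$ is a solution and $c$ is a pole of $\beta$ of order $k$, then $\nu(p)\ge ke$, because $(f^*\beta)(D)=-P_u-D\rho/\rho$ is regular at $p$.

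We can now bound the contribution of each special point to (\ref{count}).
\begin{itemize}
\item The preimages of a wild point of order $k$ are singular points of $\omega$, hence solutions. They contribute at least $kq$.
\item The preimages of a logarithmic point are poles of $\omega$. They contribute at least $q$.
\item A preimage of a tame point $c$ is either a solution, or satisfies $e\operatorname{res}_c\beta\in\Z$ and so $e\ge2$. Each preimage contributes at least one.
\end{itemize}
If the wild orders add up to two and there is no other special point, then $\chi\eta$ is exact by (\ref{dim}), which is impossible. So (\ref{count}) leaves three cases:
\begin{itemize}
\item[(i)] $q=1$, the polar divisor of $\beta$ has degree two, and there is one logarithmic point;
\item[(ii)] $q=1$, the polar divisor of $\beta$ has degree three, and there is no logarithmic point;
\item[(iii)] $q=2$, the wild orders add up to two, and the only other special point is tame. Its residue lies in $\frac12+\Z$, and it has a single preimage, which is not a solution.
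\end{itemize}
In each case the special fibres account for the whole sum (\ref{count}), and they contain no zero of $\omega$. By (\ref{zero}), a zero would have $\nu\ge1$. Hence $\omega$ has no zeros. Its non-zero residues lie exactly over the logarithmic points.

Cases (i) and (ii) therefore give series III and IV. In case (iii), if $f$ is ramified over a wild point, then $n=3$ and we are again in IV. Otherwise $n=4$. A choice of coordinate on $C$ and a rational rescaling of $g$ then bring $\chi$ to one of the two forms in V. By (\ref{dim}), the space $H(\chi\,dy)$ is one-dimensional. It is spanned by $\chi\,dy$, which has a non-zero gamma or beta integral as a period. So $\chi\eta$ is a non-zero multiple of $\chi\,dy$ modulo exact forms, and $\omega$ lies in series V.

\section{Algebraic integrating factors}\label{sec:alg}

Suppose now that $M$ is algebraic over $K(u)$. The ratio of two integrating factors is a first integral. Hence
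\begin{equation}\label{uniq}
\text{a closed algebraic $1$-form $\eta$ with $\eta(D)=0$ is a constant multiple of $\Omega$.}
\end{equation}
In particular the conjugates of $M$ are constant multiples of $M$. So a power of $M$ lies in $K(u)$, and $M=m\prod(u-a_i)^{\alpha_i}$ with $m\in K$ and $\alpha_i\in\Q$.

Choose a smooth affine curve $B$ on which $x$ is a local coordinate, the $f_i$ and $a_i$ are regular, and $m$, $f_3$ and the differences $a_i-a_l$ are invertible. The covers $Y$ form a smooth family over $B$. Remove from it the points over the poles and the singular points of $\omega$. We get a smooth affine surface $X$ on which $\Omega$ is regular. It has an automorphism $\sigma$ of order $N$ with $\sigma^*\Omega=\zeta\Omega$.

We recall some facts from mixed Hodge theory \cite{DeH}.
\begin{itemize}
\item Logarithmic $1$-forms on a smooth variety are closed, and they map isomorphically onto $F^1H^1$.
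\item Restriction and residue maps are morphisms of mixed Hodge structures, and so are strict for $F$.
\item A rational mixed Hodge substructure $V\subset H^1$ satisfies $V_\C=F^1V+\overline{F^1V}$.
\item Such a $V$ is induced by a morphism to a semi-abelian variety, which is determined by $V$ and its integral lattice. The space $F^1V$ consists of the pull-backs of the invariant forms.
\end{itemize}

Let $V\subset H^1(X,\Q)$ be the smallest mixed Hodge substructure with $[\Omega]\in V_\C$. By minimality, $V$ is stable under $\sigma^*$ and is killed by the $N$th cyclotomic polynomial in $\sigma^*$. It is non-zero, since an exact $\Omega$ would give an algebraic first integral. Thus $V_\C=\bigoplus V_j$, where $j$ runs over the units and $\sigma^*$ acts on $V_j$ as $\zeta^j$. All $V_j$ have the same positive dimension. Put $W_j=F^1V_j$, so that
\begin{equation}\label{VW}
V_j=W_j+\overline{W_{-j}}\ne0.
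\end{equation}
The next lemma is where the cubic degree of $P$ is used.

\medskip
\noindent{\bf Lemma 3.} {\it Let $k$ be the number of distinct zeros of $\omega$. If $s_j+k\ge2$, then $W_j\subset\C\Omega$.}

\pf Let $\eta\in W_j$, and regard $\eta(D)$ as a function on the generic curve $Y$. Near a point over $a_i$, take a parameter $\tau$ with $\tau^e=u-a_i$. Then $\eta$ is a combination of $d\tau/\tau$ and $dx$ with regular coefficients. The function
\[
\frac{D\tau}\tau=\frac{P(u)-P(a_i)}{e(u-a_i)}
\]
is regular. So $\eta(D)$ is regular over all finite $u$. Over infinity it has at most simple poles, because $\eta$ is regular there and $D(1/u)$ has a simple pole. It is also an eigenfunction of $\sigma$ with eigenvalue $\zeta^j$. Hence
\[
\eta(D)=p(u)\prod_i(u-a_i)^{\{j\alpha_i\}},\qquad p\in K[u],\quad \deg p\le1-s_j .
\]

Let $z$ be a zero of $\omega$, and let $Z\subset X$ be the curve over $u=z$. The field $D$ is tangent to $Z$, so $\Omega|_Z=0$. By minimality, $V$ lies in the kernel of $H^1(X)\to H^1(Z)$. Thus $\eta|_Z$ is a logarithmic form with zero class, and it vanishes. This gives $p(z)=0$.

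So $p$ has $k>1-s_j$ roots, and $p=0$. Now apply (\ref{uniq}). \epf

We cannot have $F^1V=\C\Omega$. In that case $\Omega$ would be pulled back from a one-dimensional group, which would give an algebraic first integral. By Lemma~3, therefore,
\[
s_j+k\le1\quad\text{for at least one unit } j .
\]
If $N=1$, this says that $k\le1$, and we are in series II.

Let $N\ge2$. Then all $s_j\ge1$, so $k=0$. Also $\omega$ is not exact. Indeed, if $\omega=(\rho M)_u\,du$ with $\rho\in K(u)$, then $\Omega-d(\rho M)=c(x)\,dx$. This form is $\sigma$-invariant and has eigenvalue $\zeta\neq1$, so it vanishes, and $\rho M$ is an algebraic first integral. If $n=2$, we are thus in series III.

Let $n\ge3$. Then $N\ne2$, since otherwise $s_1=n/2\ge2$. For $j\ne\pm1$, one of $W_j$, $W_{-j}$ is non-zero by (\ref{VW}), and neither contains $\Omega$. By Lemma~3, \emph{every unit $j\ne\pm1$ is definite}. There are now two cases.

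\medskip
\emph{Case 1: $\omega$ has a non-zero residue.} Let $U$ be the image of $V$ under the residue map on a fibre. It is a non-zero vector space over $\Q(\zeta)$, of Hodge type $(1,1)$. By strictness, $W_j$ maps onto $U_j\ne0$ for every unit $j$. Lemma~3 then gives $s_j=1$ for all $j\ne1$.

Since $s_j+s_{-j}=n\ge3$, the only units are $\pm1$. So $N\in\{3,4,6\}$, $s_{-1}=1$ and $s_1\ge2$. Applying Lemma~3 again gives $W_1=\C\Omega$. Hence $\Omega$ is logarithmic, which implies $\alpha_i\ge-1$. Moreover, the residue vector of $\omega$ spans $U_1$, which is a line defined over $\Q(\zeta)$. This is series VII.

\medskip
\emph{Case 2: all residues vanish.} If $n=3$, we are in series IV. If $n\ge4$ and $\pm1$ are definite, we are in series VI. Otherwise $s_1,s_{-1}\ge2$. Lemma~3 and (\ref{VW}) give $W_{-1}=0$ and $V_1=W_1=\C\Omega$.

So $\omega$ is logarithmic without residues, hence holomorphic on $Y$, and all $\alpha_i>-1$. The line $V_1$ is defined over $\Q(\zeta)$, so the ratios of the periods lie in this field. Finally, $F^1V\ne\C\Omega$ requires a unit other than $\pm1$. This is series VIII.

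\medskip
This proves the first half of Theorem~1.

\section{Construction of the equations}\label{sec:conv}

Let $\gamma(x)\in\cS$, for small $x$, be the trajectory of (\ref{flow}) starting at a form $\omega$. Call an algebraic family of forms in $\cS$ \emph{admissible} if every analytic arc in its base has admissible velocity.

\medskip
\noindent{\bf Lemma 4.} {\it Suppose $\gamma$ is covered by countably many admissible families. Then the equation generated by $\omega$ is equivalent to one with algebraic coefficients and a Darboux integrating factor.}

\pf Let $T$ be the Zariski closure of $\gamma$; it is irreducible. One of the families contains $\gamma(x)$ for uncountably many $x$, so its part over $T$ dominates $T$. By generic smoothness, all tangent vectors to $T$ are admissible on a dense open subset. Shrink this subset so that it is smooth and the spaces of admissible vectors have constant dimension along it.

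Pick $\gamma(x_1)$ in this subset, and an algebraically parametrised arc in $T$ through $\gamma(x_1)$ with velocity $\gamma'(x_1)$. Along this arc, (\ref{adm}) is a solvable linear system of constant rank for the $f_i$. It has an algebraic solution $P$ equal to $u^3+\kappa u^2$ at the initial point. By Lemma~1 and the remark after it, $u'=P$ has a Darboux integrating factor and is equivalent to the equation generated by $\gamma(x_1)$. \epf

We check the hypothesis of Lemma~4 for each series. Along $\gamma$ we have $M_x=-(MP)_u$. So the residues of $M\,du$ are constant, and so are its periods if it is algebraic. Non-exactness is an open condition, so it persists for small $x$. Below we include the normalising factor $m$ among the parameters of a family when needed.

\medskip
\emph{Series I.} Along $\gamma$ we have $\Omega=dh$, where $h$ is rational in $u$ and takes constant values at the zeros. Take the family of rational functions with differential in $\cS$ and with these values at the zeros. It is admissible by Lemma~2 with $G=h_t$.

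\medskip
\emph{Series II and III.} If $\omega$ is algebraic, its residues are algebraic functions of the parameters, and we take the family where they have the given values. Otherwise we take the family where the one given residue is non-zero and the others vanish. These are algebraic conditions, and along any arc we can normalise the non-zero residue to be constant.

In both cases $M_t\,du$ has no residues, so $M_t=G_u$ by (\ref{dim}). In series II we choose the constant of integration so that $G$ vanishes at the zero, if there is one. Lemma~2 applies.

\medskip
\emph{Series IV.} Take all non-exact forms in $\cS$ without residues. By (\ref{dim}), each of them spans its space $H(\omega)$. So $(M_t+bM)\,du$ is exact for some $b$, and Lemma~2 applies.

\medskip
\emph{Series V.} The function $f$ extends analytically along $\gamma$. In the exponential case it is $R$ minus a critical value of $R$. In the other case $1-f$ has its zeros and poles at the four singular points, and it is scaled to have critical value $1$.

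The form $\partial_x(\chi(f)\,df)=d(\chi(f)f_x)$ is exact. So the classes of $\chi(f)\,df$ and $M\,du$ are both parallel along $\gamma$. They agree at $x=0$, and hence $\gamma$ stays in series V. The pairs $(f,g)$ giving forms in $\cS$ make up countably many algebraic families. These are admissible by the same identity and Lemma~2.

\medskip
For the last three series, let $H^1_j\subset H^1(Y,\C)$ be the eigenspace with eigenvalue $\zeta^j$. Its holomorphic forms are $p(u)\prod(u-a_i)^{-\{-j\alpha_i\}}du$ with $\deg p\le s_{-j}-2$. Thus
\[
\dim H_j^{1,0}=s_{-j}-1,\qquad \dim H_j^{0,1}=s_j-1 .
\]
So $j$ is definite exactly when $H^1_j$ has a single Hodge type. Note also that a family with constant periods and no zeros is admissible, by Lemma~2.

\medskip
\emph{Series VI.} On the sum of the $H^1_j$ over all units, the monodromy preserves a lattice and a positive definite Hermitian form. It is therefore finite. The periods of the forms without residues have moderate growth, by the regularity theorem \cite{De}. Hence they are algebraic functions of the parameters. Their level set through $\omega$ is an admissible family containing $\gamma$.

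\medskip
\emph{Series VII and VIII.} Let $Y^\circ$ be $Y$ with the poles removed. We define a rational subspace $V\subset H^1(Y^\circ,\Q)$ with $[\omega]\in V_\C$.

In series VII, the residue vector of $\omega$ spans a line defined over $\Q(\zeta)$. Let $V_1=\C\omega\oplus H^1_1$ be its preimage in the $\zeta$-eigenspace, and let $V_{-1}=\overline{V_1}$. Since $s_{-1}=1$, we have $F^1V=\C\omega\oplus V_{-1}$.

In series VIII, the line $V_1=\C[\omega]$ is defined over $\Q(\zeta)$, and we let the $V_j$ be its Galois conjugates. The lines $V_1$ and $V_{-1}$ have types $(1,0)$ and $(0,1)$. Every other $V_j$ lies in an eigenspace with a single Hodge type.

In both cases $V$ is a mixed Hodge substructure. As the periods are constant, $V$, $F^1V$ and $[M\,du]$ are all constant along $\gamma$. Hence there are a fixed semi-abelian variety $A$ and a fixed invariant form $\theta$ on it such that, for each $x$, we have $M\,du=\Phi^*\theta$ for a morphism $\Phi:Y^\circ\to A$. The forms together with such morphisms make up countably many algebraic families. In each family the periods are locally constant, because they lie in the countable group of periods of $\theta$. So these families are admissible.

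\medskip
This completes the proof of Theorem~1.

\section{Relation to known integrable Abel equations}\label{sec:known}

An Abel equation with constant absolute invariant reduces, by an algebraic substitution, to a separable or a Bernoulli equation \cite{Liouville,CR1}. It has an integrating factor of series II with no zeros. If the invariant is not constant, any equivalence between equations with algebraic coefficients is itself algebraic: $\phi$ is found by equating the invariants, and $\psi_1,\psi_0$ by comparing $f_3$ and $f_2$. So among equations with algebraic coefficients, integrability by quadratures depends only on the equivalence class, and Theorem~1 is a necessary and sufficient condition.

Several of the series contain classical constructions. Algebraic first integrals, and first integrals of the form $\prod(u-a_i)^{\lambda_i}$, were studied by Korkin and Painlev\'e \cite{Korkin,Painleve}; they correspond to series I and II. A generic member of the inverse-linear class AIL of \cite{CR2} belongs to series IV and has no poles. Demina \cite{Demina} studied Liouvillian integrability of polynomial Li\'enard systems, which give Abel equations of a special shape.

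Series V and VI are related to the finite braid group orbits of affine representations classified by Cousin and Moussard \cite{CM}. In series VI--VIII the equations come from translation-invariant forms on commutative algebraic groups. For abelian surfaces this is the mechanism behind the pencils of foliations of Lins Neto \cite{LN}.

When $s_1=2$ or $s_{-1}=2$, the condition on units in series VIII is the arithmeticity criterion of Deligne and Mostow \cite{DM}. The corresponding entries of Theorem~2 are therefore among the discrete cases determined by Mostow \cite{Mostow}. Our proof does not use those tables, and it also covers the systems with $s_1,s_{-1}\ge3$.

\section{Examples}\label{sec:ex}

We begin with the proof of Theorem~3(a). Suppose there are two non-proportional Darboux integrating factors. The logarithm $H$ of their ratio is a first integral with rational differential, so $H_u$ is a rational integrating factor. For any Darboux integrating factor $M$, the form $d\log(M/H_u)$ is a multiple $c\,dH$. The coefficient $c$ is a first integral in $K(u)$, hence a constant. So the form of $M$ is $e^{cH}H_u\,du$. It has $n=0$ if $c=0$, and it is exact otherwise. This proves (a). In particular the equations in (a) have non-constant invariant.

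Next we need a way to exclude algebraic first integrals. If one exists, the first integrals in $K(u)$ form a field that is linearly disjoint from $K$ over $\C$. By L\"uroth's theorem it is a field $\C(h)$. Lemma~1, applied to $h_u$, shows that $h$ has a simple critical point at infinity. The critical value is not constant, since $h_x=-Ph_u$. The form $d\log(M/h_u)$ is a $\C(h)$-multiple of $dh$. Hence for generic $x$
\begin{equation}\label{pull}
\omega=h^*\omega_1,\qquad \deg h\ge2,\qquad h\text{ is ramified at }\infty .
\end{equation}
Here $\omega_1$ is a form on $\PP^1$ whose coefficient has a rational logarithmic derivative, and it is regular and non-zero at $h(\infty)$.

Pull-back multiplies the numbers $\alpha+1$ by the ramification index. For algebraic forms it does the same to residues, up to roots of unity. By the Riemann--Hurwitz formula, at most one of the $a_i$ can be alone in its fibre of $h$.

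\medskip
\noindent{\bf Example 1: series II, III, IV and VII.} Each of the following forms has two points $a_i$ that would be alone in their fibres. The stated properties persist along trajectories, so there is no algebraic first integral.
\begin{itemize}
\item Series II: a form with four simple poles, one zero, and pairwise incommensurable residues.
\item Series IV: a non-exact form with just three points $a_i$, where $R=0$ and the numbers $\alpha_i+1$ are irrational and pairwise incommensurable.
\item Series III and VII: the forms
\[
\frac{du}{(u-b_1)(u-b_2)(u^N-1)^{1/N}},\qquad N=2,\,3,
\]
with ratio of residues $3+e^{2\pi i/3}$. No positive power of this number is rational.
\end{itemize}

\noindent{\bf Example 2: series V.} For an integer $l\ge1$ put $w=(x^{-1}\partial_x)^le^{2x}$ and $z=w'/(2w)$. Then $z$ is rational and $z'=2-2z^2-2lz/x$. Using this relation, one checks that the second-kind equation
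\[
y'=-\frac{y(y+z)}{x(y-z)}
\]
has the integrating factor $x^{l+1/2}\,w\,e^{x(y+1/y)}y^{l-3/2}(y-z)$. It takes the form (\ref{abel}) in the variable $u=1/(y-z)$.

In (\ref{pull}), the function $h$ would have to be a M\"obius transform of $y+1/y$. The exponents $l-\frac32$ and $-l-\frac32$ at $y=0$ and $y=\infty$ would then be equal, which is false. The form is not exact either. A primitive would be $e^{x(y+1/y)}y^{1/2}$ times a Laurent polynomial, and the extreme powers of $y$ in its derivative would differ by at least two. The integrating factor is therefore unique, and Sections~\ref{sec:trans} and~\ref{sec:alg} place it in series V.

\medskip
\noindent{\bf Example 3: series VI and VIII.} Let all $\alpha_i>-1$ be rational non-integers, so that $\dim\cS=n$. Locally on $\cS$, the class of $\omega$ defines a map to $\PP(H^1_1)=\PP^{n-3}$. By Lemma~2 the kernel of its differential has dimension at most three. So this map is a submersion.

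For series VI take four exponents $-\frac34$. In (\ref{pull}), the numbers $\alpha+1$ of $\omega_1$ would be reciprocals of integers $e_i$ with $\sum(1-1/e_i)=2$, and one $e_i$ would be divisible by $4$. This forces $(e_i)=(2,4,4)$. Then $\omega_1$ is the lemniscatic differential, and the ratios of the periods of $\omega$ lie in $\Q(i)$. This fails for very general $\omega$, because the period map is a submersion.

For series VIII take a partition from Theorem~2. It has exactly one indefinite pair of units (see Section~\ref{sec:list}). Since $n\ge5$, one of the two corresponding tuples $\mu_i=\{jk_i/N\}$ has sum $s\ge3$. Put $\alpha_i=l_i-\mu_i$, with integers $l_i\ge0$ of sum $s-3$. The $\Q(\zeta)$-points are dense in $\PP(H^1_1)$, so the forms of series VIII are dense in $\cS$.

Let $E\subset\cS$ be the set of forms satisfying (\ref{pull}). For such a form, $h$ lifts to a map $Y\to Y_1$, where $Y_1$ is the cyclic cover of $\omega_1$. The genus of $Y_1$ is at least two, since its deck group acts on the holomorphic form $\omega_1$ by a root of unity of degree at least four. The Hurwitz bounds now limit $\deg h$ and leave finitely many possible exponents for $\omega_1$. So $E$ is constructible.

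The image of $H^1(Y_1)$ is a rational Hodge substructure containing $[\omega]$. It does not contain the holomorphic form $u\omega$, since this form does not vanish over infinity. Thus the periods of a form in $E$ satisfy a non-trivial linear equation on $H^1_1$ defined over $\Q(\zeta)$. There are countably many such equations, so $E$ has empty interior, and it lies in a proper subvariety.

Hence the forms of series VIII that give no algebraic first integral are still dense. By (a) and Section~\ref{sec:known}, those belonging to one equivalence class lie in a variety of dimension at most $3<n$. So there are infinitely many classes. This completes the proof of Theorem~3.

\medskip
\noindent{\bf Example 4: an explicit equation with $N=5$.} Consider
\begin{equation}\label{five}
10x(x+2)\,u'=u^3+(4x-5)u+6x ,
\end{equation}
and put
\[
Q=u^5-10u^3+10xu^2+5(4x+5)u-2x(2x+3).
\]
Direct expansion gives $10x(x+2)\,DQ=5(u^2+4x-1)Q$. So (\ref{five}) has the integrating factor
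\[
M=x^{1/10}(x+2)^{7/10}Q^{-3/5}.
\]

Suppose (\ref{pull}) holds. At each pole or singular point of $\omega_1$, the number $\vartheta=\alpha+1$ is $1/e$ with $e\ge2$, or $2/(5e)$. Since $\sum(1-\vartheta)=2$, there are exactly three such points. The polynomial $Q$ is irreducible, as its discriminant in $x$ is $4(u+1)^4(4u+9)$. The Galois group permutes its five roots transitively and respects the fibres of $h$, so the roots lie in one fibre. Hence
\[
\frac2{5e_0}+\frac1{e_1}+\frac1{e_2}=1 ,
\]
which forces $e_0=1$ and $\{e_1,e_2\}=\{2,10\}$. Then $\deg h$ equals five and is even, a contradiction. So (\ref{five}) has no algebraic first integral, and it belongs to series VIII, with partition $(1,1,1,1,1)$.

\section{Exponents of the last series}\label{sec:list}

We now prove Theorem~2. Consider tuples $\mu$ of $n\ge5$ rational numbers in $(0,1)$, with integer sum and least common denominator $N$. The \emph{conjugates} of $\mu$ are the tuples $\{j\mu\}$ for units $j$. Let $\ell=\varphi(N)/2\ge2$. Assume that at most one of the $\ell$ pairs $\pm j$ is indefinite. By (\ref{sasaki}), exactly one is. Every other pair contains one conjugate of sum $1$, which we call \emph{small}.

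If $\ell=2$, then $N=5,8,10,12$, and the assumption says only that $\mu$ is conjugate to a partition of $N$. That partition is unique. The numbers of partitions are $1$, $7$, $18$ and $41$. Direct evaluation of the $s_j$ shows that the $13$ partitions in the table also satisfy the assumption and are pairwise non-conjugate. All $80$ cases occur, by Example~3. It remains to show that there are no others with $\ell\ge3$. We use induction on $N$.

\subsection{An averaging inequality}

Let $\|\cdot\|$ be the distance to the nearest integer. Write the mean of $\|j/d\|$ over the units modulo $d$ as $\frac14(1-\epsilon(d))$. The sum of $\|a/d\|$ over all residues is $d/4$ for even $d$ and $(d^2-1)/(4d)$ for odd $d$. M\"obius inversion gives, for odd $d$,
\[
\epsilon(d)=d^{-2}\prod_{p\mid d}(-p),\qquad \epsilon(2d)=-\epsilon(d).
\]
Add entries of a small conjugate together until five remain, with denominators $d_1,\dots,d_5$. The sum of $\|\cdot\|$ over these five entries is at most $1$ for each definite pair, and at most $2$ for the indefinite pair. Averaging gives
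\begin{equation}\label{avg}
\epsilon(d_1)+\dots+\epsilon(d_5)\ge1-4/\ell .
\end{equation}

\subsection{Odd $N$}

Here $\epsilon(d_i)\le1/15$, so $\ell\le6$. Inequality (\ref{avg}) fails for $N=7,11,13,21$, which leaves $N=9,15$.

Doubling a small conjugate gives sum $1$ if some entry exceeds $\frac12$, and the indefinite sum $2$ otherwise. For both values of $N$, doubling permutes the pairs cyclically. So some small conjugate stays small under $\ell-2$ doublings. For $N=9$ it must be $(1,1,1,1,5)$. For $N=15$ one numerator lies between $8$ and $11$ and another is at least $4$, which gives $(1,1,1,4,8)$.

\subsection{$N=2m$ with $m$ odd}

Call an entry odd or even according to its numerator over $N$. The number $o$ of odd entries is even and positive. The unit $\delta=m+2$ sends an even entry $\mu_i$ to $\{2\mu_i\}$ and an odd one to $\{2\mu_i+\frac12\}$. For small $\mu$, the sum of $\{\delta\mu\}$ is $2+o/2-c$, where
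\[
c=\#\{\text{even entries}>\tfrac12\}+\#\{\text{odd entries}>\tfrac14\}+\#\{\text{odd entries}>\tfrac34\}\le3 .
\]
If one of $\{\pm\delta\mu\}$ is small, call the passage to it a \emph{step}. Steps exist because $\ell\ge3$. Equating the sum to $1$ or $n-1$ gives three kinds of step:
\[
\text{(A)}\ o=2,\ c=2;\qquad \text{(B)}\ o=4,\ c=3;\qquad \text{(C)}\ c=0,\ (n,o)=(5,4)\text{ or }(6,6).
\]

\medskip
\emph{The case $o\ge4$.} Step (B) requires three odd entries above $\frac14$. It makes the fourth exceed $\frac12$, so no step can follow it. Step (C) sends an odd numerator $k$ to $m-2k$ and an even one to $N-2k$. It multiplies the deviations of the odd entries from $\frac16$ by $-2$. These deviations are not all zero, since $N\ne6$.

So there is no closed chain of steps, and $\delta$ permutes the pairs cyclically. This gives a chain of $\ell-2$ steps, all of kind (C) except possibly the last. Before the last step the deviations are less than $\frac13$ in absolute value. They are multiples of $1/(3m)$, and of $1/m$ if $3\mid m$. For $\ell\ge4$ we get $2^{\ell-3}<m$, and $2^{\ell-3}<m/3$ if $3\mid m$. Hence $m\le15$.

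For $N=14,18$ the chain is a single step (B) or (C). This gives the four partitions of $14$ in the table and the first two partitions of $18$.

If the first two steps are (C), the initial odd numerators lie in $(N/8,N/4)$, and the even one, if present, lies in $(N/4,N/2)$.
\begin{itemize}
\item For $N=26$ there is no such partition.
\item For $N=22$ the two steps lead to $(1,1,1,1,18)$, $(1,1,1,9,10)$, $(1,1,9,9,2)$ or $(1,1,1,1,9,9)$. None of these allows the required third step.
\item For $N=30$ we get $(5,5,5,7,8)$.
\end{itemize}
For $N=30$ the chain may also be (C), (B). Then three odd numerators are at most $3$, the fourth is at most $7$, and the even one is at most $14$. This gives $(3,3,3,7,14)$.

\medskip
\emph{The case $o=2$.} Apply (\ref{avg}), adding only even entries together. Let $p<q$ be the two smallest primes dividing $m$, with $q=\infty$ if $m$ is a prime power. Each even entry contributes at most $1/(pq)$, and each odd entry at most $1/p$. The two odd entries cannot both have denominator $6$: they would equal $\frac16$ in every small conjugate, and no step would exist. Hence
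\[
1-\frac4\ell\le\frac2p+\frac3{pq}\quad(p\ge5),\qquad
1-\frac4\ell\le\frac13+\frac1q+\max\Big(\frac1q,\frac1{27}\Big)\quad(p=3).
\]
The first inequality gives $\ell\le7$ and then $m=7$. The second gives $m=9,15,21,45$.

Suppose $m=45$. If one $d_i$ is divisible by $9$, then two are, and the left side of (\ref{avg}) is at most $83/135$, which is less than $2/3$. If none is, each conjugate of the five entries arises from three pairs, and so from a definite pair. The right side of (\ref{avg}) then improves to $1$, which is again impossible.

For the remaining values of $m$, the unit $\delta$ permutes the pairs cyclically. So there is a chain of $\ell-2$ steps (A). Such a step has one of two forms.
\begin{itemize}
\item[(A1)] Both odd entries exceed $\frac14$, or one exceeds $\frac34$. The even entries have sum below $\frac12$, and all of them are doubled.
\item[(A2)] An even entry exceeds $\frac12$ and an odd entry exceeds $\frac14$. The other even entries have sum below $\frac14$ and are doubled. The result has an odd entry above $\frac12$, so the next step is not (A2).
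\end{itemize}
For $N=14$ neither form is possible. For $N=18$ we get the last three partitions of $18$ in the table.

For $N=30$ two steps are needed. Step (A2) applies only to $(16,9,2,2,1)$, and its image allows no step. After (A1), all even numerators are divisible by $4$. A second step would then have to start from $(9,9,4,4,4)$, whose preimage $(27,27,2,2,2)$ is not small.

For $N=42$ four steps are needed. In (A1) the even numerators have sum at most $20$. In (A2) those that are doubled have sum at most $8$. If the first step is (A2), then before the third step two even numerators are at least $8$ and another is at least $4$, so the third step is not (A2). Thus at most one of the first three steps is (A2). Two even numerators are then at least $16$ before the fourth step, which is impossible.

\subsection{$N$ divisible by $4$}

Now $\ell\ge4$. The unit $\iota=1+N/2$ adds $\frac12$ to the odd entries and fixes the even ones. It groups the pairs into couples, which correspond to the pairs of units modulo $N/2$.

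Let $\mu$ be small and belong to a couple of definite pairs. The sum of $\{\iota\mu\}$ is $o/2$ if an odd entry exceeds $\frac12$, and $1+o/2$ otherwise. It is less than $n-1$, so it equals $1$. Thus there are two odd entries $\mu_1,\mu_2$, and one of them exceeds $\frac12$. It follows that the tuple
\[
\big(\{2\mu_1\},\{2\mu_2\},\mu_3,\mu_3,\dots,\mu_n,\mu_n\big)
\]
is small. This holds for every such couple. The new tuple has denominator $N/2$, at least eight entries, and at most one indefinite pair. By induction, $N/2\in\{8,10,12\}$.

So the numerators of $\mu$ are $(a+N/2,\,b,\,k_3,\dots,k_n)$, with $a,b$ odd and the $k_i$ even. If $a=b$, then $\iota$ only permutes the entries, so the number of indefinite pairs is even, a contradiction. Up to $\iota$, the remaining cases are $(11,3,2,2,2)$ for $N=20$, and $(13,5,2,2,2)$, $(13,3,2,2,4)$, $(13,3,2,2,2,2)$ for $N=24$. In the first case both $j=3$ and $j=7$ are indefinite. In the others both $j=5$ and $j=7$ are. This proves Theorem~2. \epf

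\section{Conclusion}\label{sec:concl}

We end with three remarks on the scope of the classification.
\begin{itemize}
\item Theorem~1 applies to every first-order equation that is birationally equivalent to an Abel equation. This includes Li\'enard systems with rational coefficients. It also includes quadratic vector fields in the plane, which become Abel or Riccati equations in coordinates adapted to the pencil of lines through a singular point.
\item In series I--VII there is no bound on the number of poles, so the classification is by conditions on a form and not by a finite table of equations. We have not determined for which orders of the poles these conditions can be met.
\item Equations whose integration needs non-Liouvillian special functions, such as the generic members of the family in \cite{OF}, are outside the scope of Theorem~1.
\end{itemize}

\end{document}
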